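\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\tr}{tr}

\title{Polynomial-Time Certificates of Anti-Concentration\\ for All Log-Concave Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Points in isotropic position in $\R^d$ are $\delta$-anti-concentrated if every slab $|\ip{x,v}|\le\delta$, with $v$ a unit vector, contains an $O(\delta)$ fraction of them. Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan gave sum-of-squares certificates of this property for samples from product distributions and $\ell_p$ balls. Their degree is $\log d$ times a doubly exponential function of $1/\delta^2$, so both time and sample size are quasi-polynomial.

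We show that degree $\tO(1/\delta^2)$ suffices for \emph{every} log-concave distribution, in every dimension. This matches the known bound for Gaussians up to factors of $\log(1/\delta)$. Up to such factors it is optimal for certificates that treat the samples one at a time. For anti-concentrated product and unconditional distributions with bounded fourth moments, we obtain degree $\poly(1/\delta)$. One consequence is a polynomial-time algorithm for list-decodable linear regression with log-concave inliers.

The proof for log-concave distributions uses no coordinate system. It constructs a Stein kernel for the marginal $\ip{X,v}$ that is a polynomial in $v$, and bounds it from below by repeated use of Bochner's formula. The recently proved KLS conjecture reduces the problem to strongly log-concave distributions.
\end{abstract}

\section{Introduction}

A random vector $X\in\R^d$ with mean $0$ and identity covariance is \emph{$\delta$-anti-concentrated} if $\Pr[|\ip{X,v}|\le\delta]=O(\delta)$ for all unit vectors $v$. Every log-concave $X$ has this property, because its marginals are log-concave and hence have bounded density. A large sample inherits it. This argument, however, examines one direction at a time and gives an algorithm nothing to check.

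Efficient \emph{certificates} of anti-concentration were introduced for list-decodable regression \cite{KKK,RY}. They were later used for subspace recovery, covariance estimation and robust clustering \cite{BK,IK,DHKK}. These works need rotational invariance, which makes the required inequality univariate. Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan \cite{BKRTV} went beyond rotational invariance. They bound $\frac1n\sum_iw_i$ in the sum-of-squares (SoS) proof system, subject to
\begin{equation}\label{eq:program}
\mathcal A_\delta=\bigl\{\,w_i^2=w_i,\quad w_i\ip{x_i,v}^2\le\delta^2w_i\quad(i\in[n]),\qquad |v|^2=1\,\bigr\}.
\end{equation}
Their proof splits $v$ into large and small coordinates. It therefore needs a basis in which the distribution is close to a product, and its degree grows with $d$. This leaves the following question.

\begin{center}\emph{Can anti-concentration be certified for every log-concave distribution,\\ at the same cost as for the Gaussian?}\end{center}

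We answer it affirmatively, up to logarithmic factors in the degree.

\subsection{Our Results}

Throughout, $\tO$ hides a fixed power of $\log(1/\delta)$ and nothing that depends on $d$.

\begin{theorem}[Log-concave distributions, informal version of Theorem~\ref{thm:main}]\label{thm:intro1}
Take $n=d^{\tO(1/\delta^2)}$ samples from any isotropic log-concave distribution. With high probability, $\mathcal A_\delta$ implies $\frac1n\sum_iw_i\le O(\delta)$ by an SoS proof of degree $\tO(1/\delta^2)$. A semidefinite program of size $d^{\tO(1/\delta^2)}$ finds the proof.
\end{theorem}

Product distributions need not be log-concave, so we treat them separately. Recall that a distribution is \emph{unconditional} if it is invariant under sign changes of the coordinates.

\begin{theorem}[Product and unconditional distributions, informal version of Theorem~\ref{thm:product}]\label{thm:intro2}
For every anti-concentrated isotropic distribution that is product or unconditional and has bounded fourth moments, the same holds with $\poly(1/\delta)$ in place of $\tO(1/\delta^2)$.
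\end{theorem}

Both theorems pass to affine images by a change of variables, once the samples are centered and $|v|^2$ in \eqref{eq:program} is replaced by the variance along $v$.

\begin{remark}[Comparison to prior work]
The main theorem of \cite{BKRTV} has degree $D=\log d\cdot\exp(\delta^{-4})^{\exp(\delta^{-2})}$ and uses $d^D$ samples. For Gaussians, \cite{KKK} obtain degree $O(\delta^{-2}\log^2(1/\delta))$. The ``reasonably anti-concentrated'' class of \cite{BKRTV} is defined by near-independence of squared coordinates, and their moment computation also uses sign symmetry to discard odd terms. Our two theorems cover all unconditional members of that class and both families of examples given there. We make no claim about its other members.
\end{remark}

\begin{remark}[Optimality]
Our certificates are \emph{sample-wise}: they bound each $w_i$ by a polynomial in $v$ and then bound the average of these polynomials. Every such certificate needs degree $\Omega(1/\delta^2)$ in high dimension (Proposition~\ref{prop:lower}). We prove no lower bound for other SoS proofs, and we leave the logarithmic gap open.
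\end{remark}

\subsection{Applications}

\paragraph{List-decodable linear regression.}
We are given $n$ labelled points, of which $\alpha n$ are independent samples with labels $\ip{x_i,\Theta}$, where $|\Theta|\le1$. The others are adversarial. The algorithm of \cite{BKRTV} for this problem is quasi-polynomial.

\begin{theorem}[Informal version of Theorem~\ref{thm:regression}]
Fix $\alpha,\eta>0$. For inliers from any isotropic log-concave distribution, $\poly(d)$ samples and time suffice to list $O(1/\alpha)$ vectors, one of which is within squared distance $\eta$ of $\Theta$.
\end{theorem}

We measure running time by the size of the semidefinite program and do not track numerical precision.

\subsection{Technical Overview}

Write $Y=\ip{X,v}$. Any inequality that is \emph{quadratic} in a test function, such as Poincar\'e's or Bochner's, becomes an SoS proof when the test function is a polynomial in $v$. We bound the density of $Y$ using only inequalities of this kind.

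\paragraph{A polynomial Stein kernel.}
In one dimension, the Stein kernel $\xi$ of a centered density $\rho$ is defined by $\xi(y)\rho(y)=\int_y^\infty z\rho(z)\,dz$. An upper bound on $\rho$ near $0$ thus amounts to a lower bound on $\xi$. To obtain a substitute for $\xi$, we solve a Poisson equation in a metric where motion orthogonal to $v$ is cheap. A Neumann series makes the solution a polynomial of degree $\tO(1/\delta)$ in $v$. Bochner's formula then shows that $\xi^2$ has integral $\Omega(\delta)$ over the slab, while $\xi$ has integral $O(\delta)$.

\paragraph{The kernel is nearly constant on a slab.}
If $\xi$ were constant on the slab, these two estimates would give the slab mass $O(\delta)$. For an actual direction $v$, near-constancy follows from convexity of the slab, but SoS cannot restrict to that set. Instead, we take the fluctuation of $\xi$ on the slab and apply the Poisson solver to it repeatedly. Under strong log-concavity, each application lowers a Rayleigh quotient by a definite amount. The quotient cannot become negative, so it was large at the start. This forces the fluctuation to be small.

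\paragraph{Removing strong log-concavity.}
Conditioning on a very noisy observation of $X$ makes the distribution strongly log-concave. Using the KLS theorem, we show within SoS that the conditional mean and variance of $Y$ barely move. The same argument places the exponential tail of $Y$, which obstructs polynomial approximation, in an error term that is small in $L^2$.

\subsection{Related work}

Certificates of \emph{concentration} are known for Poincar\'e distributions \cite{KS}, subgaussian distributions \cite{DHPT} and log-concave distributions \cite{Sto}. Storozhenko \cite{Sto} also reduces to the strongly log-concave case, using Eldan's stochastic localization \cite{Eld}. Our conditioning is the simplest form of that localization, at a fixed time. We use the KLS conjecture as proved by Bizeul, Klartag and Lehec \cite{BKL}; see also \cite{BaK}. Statistical query lower bounds for detecting a heavy hyperplane appear in \cite{DKRS}.

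Several of our tools come from analysis. The $L^2$ approach to Pr\'ekopa's theorem goes back to Brascamp and Lieb \cite{BL}. Degenerating a metric to isolate one marginal is familiar from optimal transport \cite{CGS}, and Stein kernels were built from the Poisson equation in \cite{CFP}. The iteration in Lemma~\ref{lem:ladder} is akin to Fathi's higher-order Stein kernels and to Song and Zhang's iteration of Bochner's formula; see \cite[Section 3]{BKL}. Section~\ref{sec:product} keeps the split into large and small coordinates from \cite{BKRTV}, together with the re-weightings of \cite{BKS}. It avoids the factor $\log d$ by sampling the large coordinates.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:program} derives the main theorem from the strongly log-concave case, which is proved in Section~\ref{sec:strong}. Sections~\ref{sec:product} and~\ref{sec:regression} treat product distributions and regression. The appendices contain a tail estimate and the lower bound.

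\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive absolute constants, and $|\cdot|$ is the Euclidean norm. We assume $d\ge2$. We also assume that $\delta$ is below a small absolute constant, since otherwise the certificates are trivial. Set
\[
\ell=\log(1/\delta),\qquad t=\ell^{-6},\qquad \eps=t\delta/\ell,\qquad J=\lceil\ell^2/\eps\rceil=\tO(1/\delta),\qquad \zeta=\delta^{10}.
\]

\subsection{The Sum-of-Squares framework}

We identify polynomials in $v$ that agree on the unit sphere. A \emph{pseudo-expectation} of degree $D$ is a linear functional $\pE$ on polynomials of degree at most $D$ with $\pE1=1$ and $\pE f^2\ge0$. It satisfies a constraint $g\ge0$ if also $\pE f^2g\ge0$. We write \emph{$f\preceq g$ at degree $D$} if $\pE f\le\pE g$ for every such $\pE$ satisfying the constraints in force. For random polynomials $F,G$, possibly vector- or matrix-valued, put
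\[
[F,G]=\pE\,\E\ip{F,G},\qquad \|F\|^2=[F,F].
\]
This form is positive semidefinite, so the Cauchy--Schwarz and triangle inequalities hold. We use the following standard facts freely; see \cite{FKP,Lau}.

\begin{fact}\label{fact:sos}
\begin{enumerate}
\item[(a)] A univariate polynomial that is nonnegative on $\R$ is a sum of squares. One that is nonnegative on $[a,b]$ equals $s_0+(z-a)s_1+(b-z)s_2$, with sums of squares $s_i$ of no larger degree.
\item[(b)] $(\E FG)^2\preceq\E F^2\,\E G^2$ and $(\E F)^{2q}\preceq\E F^{2q}$.
\item[(c)] A positive semidefinite quadratic form on functions of $x$, evaluated at a function $F(x,v)$ that is polynomial in $v$, is a sum of squares.
\item[(d)] (Re-weighting.) An inequality $f\preceq g$ may be multiplied by a sum of squares. The degrees add.
\item[(e)] (Duality.) If $f\succeq0$ at degree $D$ with the sphere as the only constraint, then for every $\eta>0$, $f+\eta$ is a sum of squares of degree at most $D$ on the sphere.
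\item[(f)] (Quadrature.) A linear functional on univariate polynomials of degree at most $2q$ that is nonnegative on squares agrees with a finite positive measure up to degree $2q-1$.
\end{enumerate}
\end{fact}

The degree of each step below is at most a constant times the total degree of the polynomials and inequalities that it combines.

\subsection{Distributions}

\begin{fact}[KLS, {\cite[Theorem 1.1]{BKL}}]\label{fact:kls}
If $X$ is log-concave with covariance $A$, then $\operatorname{Var}f(X)\le C\,\E\ip{A\nabla f,\nabla f}$ for all locally Lipschitz $f\in L^2$.
\end{fact}

Let $X$ be centered and log-concave, $Y=\ip{X,v}$ and $Q=\E Y^2$. In the spirit of \cite{KS}, apply Fact~\ref{fact:kls} to $Y^q$ and use $(\E Y^q)^2\preceq Q\,\E Y^{2q-2}$. This gives $\E Y^{2q}\preceq Cq^2Q\,\E Y^{2q-2}$, and hence the certificate of \cite{Sto}:
\begin{equation}\label{eq:moments}
\E Y^{2q}\preceq(Cq)^{2q}Q^q .
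\end{equation}

\begin{definition}
A distribution $\mu=e^{-V}dx$ is \emph{regular} if it is centered, $V$ is smooth with all derivatives of polynomial growth, and the eigenvalues of $\nabla^2V$ lie in $[t,2\delta^{-4}]$. A pseudo-expectation on the sphere is \emph{admissible} for $\mu$ if it satisfies $\frac14\le\E_\mu\ip{x,v}^2\le4$.
\end{definition}

A \emph{field} is a polynomial in $v$ whose coefficients are smooth functions of $x$ with all derivatives of polynomial growth. Derivatives always act on $x$. Let $\nabla^*U=\ip{\nabla V,U}-\operatorname{div}U$ be the adjoint of $\nabla$ in $L^2(\mu)$, and let $\cL=\nabla^*\nabla$. Two integrations by parts give Bochner's formula
\begin{equation}\label{eq:bochner}
\E(\nabla^*U)^2=\E\ip{U,\nabla^2V\,U}+\E\tr\bigl((\nabla U)^2\bigr).
\end{equation}
A regular $\mu$ has Poincar\'e constant at most $1/t$, and $\cL$ is invertible on fields of mean zero \cite[Lemma 2.1]{BKL}. The semigroup $P_u=e^{-u\cL}$ is that of the Langevin diffusion $X_u$. It satisfies $\nabla P_uf(x)=\E[\mathcal J_u^\top\nabla f(X_u)\mid X_0=x]$, where the Jacobian solves $\dot{\mathcal J}_u=-\nabla^2V(X_u)\mathcal J_u$ with $\mathcal J_0=I$. So $\mathcal J_u$ has operator norm at most $1$ if $V$ is convex, and at most $e^{-tu}$ if $\mu$ is regular.

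\subsection{Polynomial approximation to the box indicator}\label{sec:box}

We use a classical bump function with small bandwidth and fast decay:
\[
\beta(u)=\prod_{i\le\delta^{-2}}\frac{\sin(u/i)}{u/i},\qquad b=\beta^2,\qquad \kappa_\sigma(z)=\frac{b(z/\sigma)}{\sigma\int b}.
\]
We have $0\le b\le1$, $b\ge1-\pi^2/18>0.45$ on $[-1,1]$, and $b(u)u^{2j}\le j!^2$ for $j\le\delta^{-2}$. Hence $0.9\le\int b\le4$, and $\kappa_\sigma$ is an even probability density with variance at most $9\sigma^2$. Since $\beta$ is the characteristic function of a variable bounded by $3\ell$, we have $|\beta^{(j)}|\le(3\ell)^j$.

Let $s=\lceil10\ell\rceil$ and $M=2es$. For $j\le1/\eps$,
\begin{equation}\label{eq:doubling}
b(u)u^{2j}\le j!^2M^{2j}\bigl(b(u)+\delta^{20}\bigr).
\end{equation}
This is clear for $|u|\le M$. Otherwise $b(u)u^{2j}\le(j+s)!^2M^{-2s}\le j!^24^j(2s/M)^{2s}$.

Fix a scale $\sigma\in[\delta,\delta^{1/5}]$. With $C_0$ a large constant, put
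\[
\Omega=\frac{6\ell}{\sigma},\quad m=m_\sigma=\Bigl\lceil \frac{C_0\Omega^2}{t}\Bigr\rceil+J,\quad R=10\sqrt{\frac{5m}{t}},\quad N_\sigma(z)=e^{-3m}\bigl(1+(z/R)^{10m}\bigr).
\]
Note that $m_\sigma=\tO(\sigma^{-2}+\delta^{-1})$. Suppose $|g^{(j)}|\le\Omega^j$ for all $j\ge0$, and let $\hat g$ be the Taylor polynomial of $g$ at $0$ of degree $m-1$. Then
\[
|g(z)-\hat g(z)|\le(\Omega|z|)^m/m!\le e^{-4m}|z/R|^m .
\]
Also $(2R)^{O(1/\eps)}=e^{O(m/\ell)}$. This gives the following \emph{truncation rule}. Take a product of at most four such functions and a factor $\delta^{-O(1)}(z-y)^j$, with $|y|\le1$ and $j\le2/\eps$. Replacing each $g$ by $\hat g$ changes the product by at most $N_\sigma(z)$. The same holds for its derivative, and for $z$ times its integral from $0$.

For $|y|\le1$, let $B=B_{\sigma,y}=\hat g^2$, where $g(z)=\beta((z-y)/\sigma)$. The rule and \eqref{eq:doubling} give $B\ge\frac13$ on $[y-\sigma,y+\sigma]$. They also give, on all of $\R$ and for $j\le1/\eps$,
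\begin{equation}\label{eq:B}
B\le1+N_\sigma,\qquad B^2\le B+2N_\sigma,\qquad \frac{(z-y)^{2j}}{j!^2}B\le(M\sigma)^{2j}(B+\delta^{20})+2N_\sigma .
\end{equation}

\section{Anti-concentration program}\label{sec:program}

A \emph{sample-wise certificate} of $\frac1n\sum_iw_i\le\gamma$ consists of polynomials $F_i(v)$ and two kinds of SoS proofs. The first derives $w_i\le F_i$ from the sphere constraint and the two constraints of index $i$ in \eqref{eq:program}. The second derives $\frac1n\sum_iF_i\le\gamma$ from the sphere constraint. The search for such a certificate of degree $D$ is a semidefinite program of size $n\,d^{O(D)}$.

\begin{theorem}[Certifying anti-concentration]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $0<\delta<1/2$ and $D=C\delta^{-2}\log^C(2/\delta)$. Let $x_1,\dots,x_n$ be $n\ge d^D$ independent samples from an isotropic log-concave distribution on $\R^d$. With probability at least $0.999$, there is a sample-wise certificate of degree at most $D$ for
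\[
\mathcal A_\delta\ \vdash\ \Bigl\{\frac1n\sum_{i\in[n]}w_i\le C\delta\Bigr\}.
\]
\end{theorem}

We state three ingredients, deduce the theorem, and prove the ingredients afterwards. The first reduces the problem to a single sample.

\begin{definition}
A \emph{majorant} for $X$ of degree $D$ and value $\gamma$ is a random polynomial $F(v)$ of degree at most $D$, depending on $X$ and on auxiliary randomness, such that:
\begin{enumerate}
\item[(i)] almost surely, $w\le F$ has a degree-$D$ SoS proof from $w^2=w$, $w\ip{X,v}^2\le\delta^2w$ and $|v|^2=1$;
\item[(ii)] $\E F\preceq\gamma$ at degree $D$;
\item[(iii)] $\E F(v)^2\le2^D$ for every unit vector $v$.
\end{enumerate}
\end{definition}

\begin{lemma}[Passing to samples]\label{lem:sampling}
If $X$ has such a majorant, then with probability at least $0.999$, $n\ge1000\,\delta^{-2}(2d+2)^D$ samples have a sample-wise certificate of degree $2D$ for the bound $\gamma+2\delta$.
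\end{lemma}

The second ingredient replaces $X$ by a regular distribution, up to a small shift and a small error.

\begin{lemma}[Decomposing a marginal]\label{lem:decomp}
Let $X$ be isotropic and log-concave. On an enlarged probability space there are a random variable $\theta$ and a decomposition $\ip{X,v}=\hat Y+\alpha+\Delta$ with the following properties.
\begin{enumerate}
\item $\hat Y=\ip{\hat X,\hat v}$, where the law of $\hat X$ given $\theta$ is regular. The polynomial map $v\mapsto\hat v$ is determined by $\theta$ and has degree $\tO(1)$. It pushes every pseudo-expectation on the sphere to one that is admissible for this law.
\item $\alpha$ is a linear form in $v$, determined by $\theta$, and $\E\alpha^{2q}\preceq(Cq/\ell^4)^q$ for all $q\ge1$.
\item $\E\Delta^2\preceq C\delta^4$ and $\E\Delta^4\preceq C$ at degree $\tO(1)$.
\end{enumerate}
\end{lemma}

The third ingredient is the main step.

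\begin{theorem}[Regular distributions]\label{thm:strong}
There is an absolute constant $c_0\in(0,\frac12]$ such that, for every regular $\mu$ and every $|y|\le c_0$, admissible pseudo-expectations satisfy $\E_\mu B_{11\delta,y}(\ip{x,v})\preceq C\delta$ at degree $\tO(\delta^{-2})$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sampling}, it suffices to find a majorant of degree $\tO(\delta^{-2})$ and value $O(\delta)$. Take the decomposition of Lemma~\ref{lem:decomp}. Put $\sigma=11\delta$, $s=\lceil10\ell\rceil$ and $N=N_\delta(\alpha)$.

We locate the shift using the squares $\Phi_y=B_{\delta,-y}(\alpha)/(\delta\int b)$, which approximate $\kappa_\delta(\alpha+y)$. With integrals taken over $|y|\le c_0$, the truncation rule gives three univariate inequalities in $\alpha$:
\begin{equation}\label{eq:partition}
\tfrac12-(2\alpha/c_0)^{2s}-N\le\int\Phi_y\le1+N,\qquad \int\Phi_y\,(\alpha+y)^2\le9\delta^2+N .
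\end{equation}
We also have $1\le3B_{\sigma,y}(z)+(z-y)^2/\sigma^2$ on $\R$. Since $\hat Y-y=\ip{X,v}-(\alpha+y)-\Delta$, the constraints on $w$ prove
\[
w\le3B_{\sigma,y}(\hat Y)+3\sigma^{-2}\bigl(\delta^2w+(\alpha+y)^2w+\Delta^2\bigr).
\]
Multiply by $\Phi_y$, integrate, and apply \eqref{eq:partition}. The coefficient of $w$ is $\frac12$ on the left and $30\delta^2/\sigma^2<\frac14$ on the right. This is an SoS proof of $w\le F$, where
\[
F=12\int\Phi_y\,B_{\sigma,y}(\hat Y)+4(2\alpha/c_0)^{2s}+\delta^{-2}\bigl(\Delta^2+N+\Delta^2N\bigr).
\]

Property 2 gives $\|N\|\le\zeta$ and $\E(2\alpha/c_0)^{2s}\preceq\zeta$. With property 3, the last term of $F$ has expectation $\preceq C\delta^2$. For the first term, condition on $\theta$, apply Theorem~\ref{thm:strong}, and re-weight by $\Phi_y$. The resulting expectation is $\preceq C\delta\,\E\int\Phi_y\preceq2C\delta$. This proves (ii) at degree $\tO(\delta^{-2})$.

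Finally, $F$ is a polynomial of degree $\tO(\delta^{-2})$ in $\hat Y,\alpha,\Delta$, with coefficients at most $e^{\tO(1/\delta)}$. For a fixed unit vector $v$, each of these three variables has $2q$-th moment at most $(Cq)^{2q}$, by \eqref{eq:moments} and property 2. So $\E F(v)^2\le e^{\tO(\delta^{-2})}$, which is (iii).
\end{proof}

\subsection{Passing to samples}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Draw independent copies $(x_i,F_i)$ of $(X,F)$, and let $f=\frac1n\sum_iF_i-\E F$. Let $\phi_1,\dots,\phi_K$, with $K\le(d+1)^D$, be an orthonormal basis of the polynomials of degree at most $D$ under the uniform measure on the sphere. Rotational invariance gives $\sum_j\phi_j^2=K$. By Cauchy--Schwarz, every $\pE$ of degree $2D$ satisfies
\[
(\pE f)^2\le\pE f^2\le K\int_{S^{d-1}}f^2 .
\]
The right side has expectation at most $K2^D/n$, so it is at most $\delta^2$ with probability $0.999$. On this event $\frac1n\sum_iF_i\preceq\gamma+\delta$, and duality supplies the SoS proof.
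\end{proof}

\subsection{Handling general log-concave distributions}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $G_0,G$ be independent standard Gaussian vectors, and set
\[
\tilde X=X+\delta^2G_0,\qquad \theta=\sqrt t\,\tilde X+G,\qquad \tilde Y=\ip{\tilde X,v}.
\]
The potential of $\tilde X$ is smooth and convex, with Hessian at most $\delta^{-4}I$ and derivatives of polynomial growth \cite[Section 2]{BKL}. Conditioning on $\theta$ adds $tI$ to the Hessian. Let $a$ and $A$ be the conditional mean and covariance, and let $Q=v^\top Av$. The eigenvalues of $A$ lie in $[0,1/t]$.

\emph{Step 1: the conditional moments barely move.}
Let $P_u$ be the semigroup of $\tilde X$, and let $T=C\ell$. For $j\in\{1,2\}$, put $f=\tilde Y^j$ and $W=\int_0^T\nabla P_uf\,du$, so that $f-P_Tf=\nabla^*W$. For a smooth test function $\Psi$, integrate by parts first in $\tilde X$ and then in $G$:
\[
\E[\Psi(\theta)\,\nabla^*W]=\sqrt t\,\E\ip{\nabla\Psi(\theta),W}=\sqrt t\,\E[\Psi(\theta)\ip{W,G}].
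\]
Therefore $\E[f\mid\theta]=\E f+\alpha_j+\varrho_j$, where
\[
\alpha_j=\sqrt t\,\E[\ip{W,G}\mid\theta],\qquad \varrho_j=\E[P_Tf-\E f\mid\theta].
\]
By Fact~\ref{fact:kls}, $P_T$ contracts variance by a factor $e^{-cT}$. So $\|\varrho_j\|\le\zeta$.

Next, $\alpha_j$ is a conditional expectation of $j\sqrt t\,T\ip{X_u,v}^{j-1}\ip{\mathcal J_uG,v}$. Here $u$ is uniform in $[0,T]$, and the diffusion starts at $\tilde X$ and is independent of $G$. Apply Fact~\ref{fact:sos}(b), integrate out $G$, and use $|\mathcal J_u^\top v|^2\preceq1$. This gives $\E\alpha_j^{2q}\preceq(8qtT^2)^q\,\E\tilde Y^{2q(j-1)}$. By \eqref{eq:moments},
\begin{equation}\label{eq:alpha}
\E\alpha_1^{2q}\preceq(Cq/\ell^4)^q,\qquad \E\alpha_2^{2q}\preceq(Cq^3/\ell^4)^q .
\end{equation}
So $\alpha=\alpha_1$ has property 2. Moreover $Q-1=\alpha_*+\varrho_*$, with
\[
\alpha_*=\alpha_2-\alpha_1^2,\qquad\varrho_*=\delta^4+\varrho_2-\varrho_1(2\alpha_1+\varrho_1).
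\]
For $s=\lceil10\ell\rceil$, \eqref{eq:alpha} gives $\E(4\alpha_*)^{2s}\preceq(C/\ell)^s\le\zeta$. The sixth moments of $\alpha_1$ and of $\alpha_1+\varrho_1=\E[\tilde Y\mid\theta]$ are $\preceq C$. Hence
\[
\|\varrho_1(2\alpha_1+\varrho_1)\|^2\le\|\varrho_1\|\,\|\varrho_1(2\alpha_1+\varrho_1)^2\|\le C\zeta,
\]
and $\|\varrho_*\|^2\le C\delta^8$.

\emph{Step 2: enforcing admissibility.}
Let $\chi$ be the Bernstein polynomial of degree $O(\ell/t^2)$ on $[0,1/t]$ for the indicator of $[\frac38,2]$. It takes values in $[0,1]$ on this interval. By Hoeffding's inequality, $\chi\ge1-\zeta$ on $[\frac12,\frac32]$ and $\chi\le\zeta$ outside $[\frac14,4]$.

Put $\psi=1-\chi(Q)$. Both $Q$ and $1/t-Q$ are sums of squares on the sphere, so Fact~\ref{fact:sos}(a) applies to polynomials in $Q$. Using $8z^2\le\frac12+(4z)^{2s}$, we get
\[
\psi\preceq4\psi\,(Q-1)^2+\zeta\preceq\tfrac12\psi+(4\alpha_*)^{2s}+8\varrho_*^2+\zeta .
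\]
Thus $\E\psi\preceq C\delta^8$.

Fact~\ref{fact:sos}(a) also gives a polynomial map $v'$ of degree $\tO(1)$ with $|v'|^2=1-\chi(Q)^2$. Let $G'$ be a fresh standard Gaussian vector of matching dimension, and set
\[
\hat X=(\tilde X-a,\ G'),\qquad\hat v=(\chi(Q)\,v,\ v').
\]
Given $\theta$, the law of $\hat X$ is regular and $|\hat v|^2=1$. The conditional variance of $\hat Y$ is $\chi(Q)^2Q+1-\chi(Q)^2$. As a polynomial in $Q$, this takes values in $[\frac14,4]$ on $[0,1/t]$. That proves property 1.

The remainder is
\[
\Delta=-\delta^2\ip{G_0,v}+\varrho_1+\bigl(\psi\ip{\tilde X-a,v}-\ip{G',v'}\bigr).
\]
The bracket has conditional second moment $\psi^2Q+1-\chi(Q)^2\preceq(2+1/t)\psi$. So $\E\Delta^2\preceq C\delta^4$. Finally, $\ip{X,v}$, $\hat Y$ and $\alpha$ have fourth moments $\preceq C$, and hence so does $\Delta$.
\end{proof}

\section{Certifiable Anti-Concentration under strong log-concavity}\label{sec:strong}

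This section proves Theorem~\ref{thm:strong}. Fix a regular $\mu$, let $\E=\E_\mu$ and $Y=\ip{x,v}$, and take all pseudo-expectations to be admissible. For a vector field $U$ write $U_\perp=U-\ip{v,U}v$. For a scalar field $F$ define the energy
\[
\cE(F)=\|\ip{v,\nabla F}\|^2+\eps^{-1}\|(\nabla F)_\perp\|^2 .
\]
The proof has three parts.
\begin{itemize}
\item Lemma~\ref{lem:solver} solves the Poisson equation for this energy by a polynomial in $v$.
\item Lemma~\ref{lem:slab} estimates the first two moments of the resulting Stein kernel on a slab.
\item Lemmas~\ref{lem:ladder} and~\ref{lem:twoscale} show that the kernel is nearly constant there.
\end{itemize}

\subsection{Solving the Poisson equation along a direction}

\begin{lemma}[Polynomial solver]\label{lem:solver}
For each scalar field $f$ with $\E f=0$ there is a vector field $U$ of degree at most $\deg f+2J$, not depending on $\pE$, such that $\nabla^*U=f$ and $\xi=\ip{v,U}$ satisfies
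\begin{equation}\label{eq:energy}
\cE(\xi)+t\|U\|^2\le(1+\zeta)\|f\|^2 .
\end{equation}
In particular, $\E[f\,g(Y)]=\E[\xi\,g'(Y)]$ for every univariate polynomial $g$.
\end{lemma}

\begin{proof}
Let $\Pi=\nabla\cL^{-1}\nabla^*$ be the orthogonal projection onto gradients. Define
\[
W_0=\nabla\cL^{-1}f,\qquad W_{j+1}=(1-\eps)\,\Pi(vv^\top W_j),\qquad W=\sum_{j<J}W_j .
\]
Let $\Lambda=I-(1-\eps)vv^\top$ and $U=\Lambda W+W_J$. Since $\nabla^*\Pi=\nabla^*$, the sum telescopes to $\nabla^*\Lambda W=f-\nabla^*W_J$. So $\nabla^*U=f$.

We first show that $W_J$ is negligible. The derivative of a gradient is symmetric, so \eqref{eq:bochner} gives $t\|W_0\|^2+\|\nabla W_0\|^2\le\|f\|^2$. For any vector field $F$, it also gives
\[
\|\nabla\Pi F\|^2\le\|\nabla^*F\|^2\le\|\nabla F\|^2+2\delta^{-4}\|F\|^2 .
\]
Both $\Pi$ and $vv^\top$ are contractions for $\|\cdot\|$. By induction,
\[
\|W_j\|^2\le(1-\eps)^{2j}\|f\|^2/t,\qquad\|\nabla W_j\|^2\le(1-\eps)^{2j}(1+2j\delta^{-4}/t)\|f\|^2 .
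\]
As $(1-\eps)^J\le e^{-\ell^2}$, the norms of $W_J$, $\nabla W_J$ and $\nabla^*W_J$ are at most $\delta^{20}\|f\|$.

Now let $H=\nabla W$, which is symmetric, and let $I_\perp=I-vv^\top$. On the sphere,
\[
\tr\bigl((\Lambda H)^2\bigr)=\eps^2\ip{v,Hv}^2+2\eps|(Hv)_\perp|^2+|I_\perp HI_\perp|^2,\qquad\nabla\ip{v,\Lambda W}=\eps Hv .
\]
So \eqref{eq:bochner}, applied to $\Lambda W$, yields $\cE(\ip{v,\Lambda W})+t\|\Lambda W\|^2\le\|f-\nabla^*W_J\|^2$. Adding $W_J$ and using the triangle inequality proves \eqref{eq:energy}.
\end{proof}

From now on, $U$ and $\xi$ without subscripts denote the solution for $f=Y$. By admissibility,
\begin{equation}\label{eq:five}
\cE(\xi)+t\|U\|^2\le5 .
\end{equation}
The next lemma controls the errors from the truncation rule. It is proved in Appendix~\ref{app:tails}.

\begin{lemma}[Tails]\label{lem:tails}
For $\sigma\in[\delta,\delta^{1/5}]$, we have $\E[(1+|U|^2)N_\sigma(Y)]\preceq e^{-m_\sigma}$ at degree $O(m_\sigma)$.
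\end{lemma}

\subsection{Moments of the Stein kernel on a slab}

For $B=B_{\sigma,y}(Y)$, define the following polynomials in $v$:
\[
p_\sigma=\E B,\qquad a_1=\E[\xi B],\qquad a_2=\E[\xi^2B].
\]

\begin{lemma}\label{lem:slab}
There are absolute constants $c_0,c_1>0$ such that, for $\sigma\in[\delta,\delta^{1/5}]$ and $|y|\le c_0$, at degree $O(m_\sigma)$,
\[
c_1\sqrt t\,\sigma\preceq p_\sigma\preceq2,\qquad a_1^2\preceq C\sigma^2,\qquad a_2\succeq c_1\sigma .
\]
\end{lemma}

\begin{proof}
The bound $p_\sigma\preceq2$ follows from \eqref{eq:B} and Lemma~\ref{lem:tails}. For the rest, fix $\pE$. By Fact~\ref{fact:sos}(f), there are positive measures $\nu_0,\nu_2$ on $\R$ with
\[
\int g\,d\nu_0=[1,g(Y)],\qquad\int g\,d\nu_2=[\xi,\xi\,g(Y)]\qquad(\deg g\le10m_\sigma).
\]
Let $Z$ have density $\kappa_\sigma$, and put
\[
\rho_0=\kappa_\sigma*\nu_0,\qquad\rho_1(y)=\int z\,\Pr[y+Z\le z]\,d\nu_0(z),\qquad\rho_2=\kappa_\sigma*\nu_2 .
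\]
Note that $a_1=\E[Yg(Y)]$ for any antiderivative $g$ of $B_{\sigma,y}$. So for $|y|\le1$, the truncation rule and Lemma~\ref{lem:tails} show that $\pE p_\sigma,\pE a_1,\pE a_2$, divided by $\sigma\int b$, are within $\zeta$ of $\rho_0(y),\rho_1(y),\rho_2(y)$ respectively.

\emph{First moment.}
The probability measure $\nu_0$ is centered and has variance in $[\frac14,4]$. Its fourth moment is bounded, by \eqref{eq:moments}. So $c\le\int z_+\,d\nu_0\le2$. The integrand of $\rho_1(y)$ differs from $z_+$ by at most $\E|y+Z|\le|y|+3\sigma$. Thus, for a small $c_0$, we have $c\le\rho_1\le C$ on $[-2c_0,2c_0]$. This gives $0\preceq a_1\preceq C\sigma$, and hence $a_1^2\preceq C\sigma^2$. Since $B$ is a square, Cauchy--Schwarz also gives
\begin{equation}\label{eq:product}
(\rho_0+\zeta)(\rho_2+\zeta)\ge c\qquad\text{on }[-2c_0,2c_0].
\end{equation}

\emph{Continuity of the second moment.}
For $y<y'\le\infty$, let $\varphi=\kappa_\sigma*\mathbf 1_{[y,y']}$. Then $0\le\varphi\le1$, $|\varphi^{(j)}|\le\Omega^j$, and
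\[
\int\varphi'\,d\nu_2=\rho_2(y)-\rho_2(y'),\qquad\int\varphi^2\,d\nu_2\le\int_y^{y'}\rho_2 .
\]
Pairing the equation $\nabla^*U=Y$ with $\xi\hat\varphi(Y)$ gives
\[
[\xi,\xi\hat\varphi'(Y)]=[\xi\hat\varphi(Y),\,Y-\ip{v,\nabla\xi}]-[U\hat\varphi(Y),\,(\nabla\xi)_\perp].
\]
Apply Cauchy--Schwarz, \eqref{eq:five} and Lemma~\ref{lem:tails}. With $\eta=6\sqrt{\eps/t}=6\sqrt{\delta/\ell}$, we obtain
\begin{equation}\label{eq:continuity}
|\rho_2(y)-\rho_2(y')|\le5\Bigl(\int_y^{y'}\rho_2\Bigr)^{1/2}+\eta .
\end{equation}
Taking $y'=\infty$ shows $\rho_2\le5\|\xi\|+\eta\le C/\sqrt t$. With \eqref{eq:product}, this proves the lower bound on $p_\sigma$.

\emph{Lower bound on the second moment.}
Fix $|y|\le c_0$, and let $S$ be the maximum of $\rho_2$ on $[y,y+u]$. By \eqref{eq:continuity}, $S\le\rho_2(y)+\eta+5\sqrt{uS}$. So $S\le2\rho_2(y)+2\eta+25u$. Since $\rho_0$ is a probability density, \eqref{eq:product} implies
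\[
2\ge\int_0^{c_0}\bigl(\rho_0(y+u)+\zeta\bigr)du\ge c\int_0^{c_0}\frac{du}{2\rho_2(y)+3\eta+25u}.
\]
The last integral diverges as $2\rho_2(y)+3\eta\to0$. So this quantity is at least an absolute constant. As $\eta$ and $\zeta$ are small, $a_2\succeq c_1\sigma$.
\end{proof}

We have $e^{-m_\sigma}\le\delta^{2/\eps+20}$. So \eqref{eq:B}, Lemma~\ref{lem:tails} and the lower bound on $p_\sigma$ give
\begin{equation}\label{eq:window}
\E B^2\preceq2p_\sigma,\qquad\E[(Y-y)^{2j}B]\preceq2\,j!^2(M\sigma)^{2j}p_\sigma\qquad(j\le1/\eps).
\end{equation}

\subsection{Iterating the solver}

The next lemma says that a field which is nearly orthogonal to polynomials in $Y$ is nearly orthogonal to every field of low energy.

\begin{lemma}\label{lem:ladder}
Let $0<\lambda\le t/(8\eps)$, $k=\lceil3\lambda/t\rceil$ and $s>0$. Let $f,e_1,\dots,e_k$ be scalar fields such that, identically in $v$,
\begin{equation}\label{eq:matching}
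\E[f\,g(Y)]=\sum_{j=1}^k\E[e_j\,g^{(j)}(Y)]\qquad\text{for all polynomials $g$ with }\deg g\le k .
\end{equation}
Suppose $\|f\|\le s$ and $\|e_j\|\le s(32\lambda)^{-j/2}$ for all $j$. Then every scalar field $F$ satisfies $[f,F]^2\le s^2\cE(F)/\lambda$. If these fields have degree at most $D$, it suffices that $\pE$ has degree $O(D+kJ)$.
\end{lemma}

\begin{proof}
Put $f_0=f$. Given $f_j$, let $U_j,\xi_j$ be its solution from Lemma~\ref{lem:solver}, and put $f_{j+1}=\xi_j-e_{j+1}$. The last assertion of Lemma~\ref{lem:solver} shows by induction that
\[
\E[f_j\,g(Y)]=\sum_{i>j}\E[e_i\,g^{(i-j)}(Y)]\qquad(\deg g\le k-j).
\]
In particular $\E f_j=0$, so the construction is valid for all $j\le k$.

Let $H_j=\|\xi_j\|^2+\eps\|(U_j)_\perp\|^2$ and $\lambda_j=\|f_j\|^2/H_j$. For any field $F$,
\begin{equation}\label{eq:dual}
[f_j,F]^2=[U_j,\nabla F]^2\le H_j\,\cE(F).
\end{equation}
It therefore suffices to show $H_0\le s^2/\lambda$. Suppose not. Then $\lambda_0<\lambda$. We prove by induction on $j\le k$ that
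\[
\lambda_j\le2\lambda,\qquad H_j\ge s^2\lambda^{-1}(8\lambda)^{-j}.
\]

Assume this up to some $j<k$. Inequality \eqref{eq:energy} reads $\cE(\xi_j)+t\|U_j\|^2\le(1+\zeta)\lambda_jH_j$. Since $\lambda\eps\le t/8$, it gives $\eps\|U_j\|^2\le H_j/2$, and so $\|\xi_j\|^2\ge H_j/2$. Also, the coefficient of $\|(U_j)_\perp\|^2$ is larger on the left than on the right. Dropping this term and using $2\zeta\lambda\le t/2$, we get
\[
\cE(\xi_j)\le(\lambda_j-t/2)\|\xi_j\|^2 .
\]
Let $\gamma_j=\|e_{j+1}\|/\|\xi_j\|$. Then $\gamma_j^2\le(32\lambda)^{-j-1}\cdot2\lambda(8\lambda)^j=4^{-j-2}$. The angle between $f_{j+1}$ and $\xi_j$ has sine at most $\gamma_j$. So \eqref{eq:dual} yields
\[
(1-\gamma_j^2)\|f_{j+1}\|^2\|\xi_j\|^2\le[f_{j+1},\xi_j]^2\le H_{j+1}(\lambda_j-t/2)\|\xi_j\|^2 .
\]
Thus $H_{j+1}>0$ and $\lambda_{j+1}\le\lambda_j/(1-\gamma_j^2)-t/2$. Since $\sum_i\gamma_i^2\le\frac1{12}$, it follows that
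\begin{equation}\label{eq:descent}
\lambda_{j+1}\le\tfrac{12}{11}\lambda-(j+1)t/2 .
\end{equation}
Finally, $H_{j+1}\ge\|f_{j+1}\|^2/(2\lambda)\ge\frac9{16}\cdot\frac{H_j}{4\lambda}\ge\frac{H_j}{8\lambda}$. This completes the induction. But \eqref{eq:descent} now gives $\lambda_k<0$, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:strong}}

We apply Lemma~\ref{lem:ladder} to the fluctuation of $\xi$ on a slab of width $\sigma$. To keep the degree low, the corrections $e_j$ are placed on a wider slab, of width about $\sqrt\sigma$. Fix $|y|\le c_0$ throughout.

\begin{lemma}[From a coarse scale to a fine scale]\label{lem:twoscale}
Let $\sigma\in[\delta,\sqrt\delta]$, $\lambda=20/(c_1\sigma)$ and $r=(3M\sqrt{32\lambda})^{-1}=\Theta(\sqrt\sigma/\ell)$. Suppose that $p_r\preceq p_+$ at degree $D_0$, for a number $p_+\ge r$. Then $p_\sigma\preceq C\sigma$ at degree
\[
O(D_0)+\tO\Bigl(\frac1{\sigma^2}+\frac{p_+}{r}\cdot\frac1{\sigma\delta}\Bigr).
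\]
The constant $C$ does not depend on $p_+$.
\end{lemma}

\begin{proof}
Let $k=\lceil3\lambda/t\rceil$. For small $\delta$ we have $\lambda\le t/(8\eps)$, $k\le1/\eps$ and $\sigma\le r\le\delta^{1/5}$. Let $B,p=p_\sigma,a_1,a_2$ refer to the scale $\sigma$, and let $B_r=B_{r,y}(Y)$. By Lemma~\ref{lem:slab}, $p_r\succeq p_-:=c_1\sqrt t\,r$. Define
\[
\omega=\bigl(1-(1-p_r/p_+)^q\bigr)^k,\qquad q=\lceil(p_+/p_-)\log(2k)\rceil .
\]
This polynomial is divisible by $p_r^k$, and Fact~\ref{fact:sos}(a) gives $\frac14\preceq\omega^2\preceq1$. Fix $\pE$ and set
\[
F=\omega\,(p\,\xi-a_1),\qquad f=BF,\qquad S=[f,F]=\pE\bigl[\omega^2(p^2a_2-p\,a_1^2)\bigr],\qquad s=\sqrt{S+\zeta}.
\]
Then $\E f=0$ and $S\ge0$. The factors $\omega^2,p^2,a_1^2$ are bounded, so \eqref{eq:B} and Lemma~\ref{lem:tails} give $\|f\|\le s$.

\emph{Constructing the corrections.}
Let
\[
\phi_i=\E[f\,(Y-y)^i]/i!,\qquad\pi_i=\E[B_r(Y-y)^i]/i!,
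\]
so that $\phi_0=0$ and $\pi_0=p_r$. Define $u_1,\dots,u_k$ recursively by
\begin{equation}\label{eq:triangular}
p_ru_i=\phi_i-\sum_{1\le j<i}\pi_{i-j}u_j .
\end{equation}
Each $\phi_i$ is divisible by $p_r^k$. By induction, $u_i$ is a polynomial in $v$ divisible by $p_r^{k-i}$. Put $e_j=u_jB_r$. Then \eqref{eq:triangular} is exactly \eqref{eq:matching} for $g(z)=(z-y)^i/i!$.

\emph{Bounding the corrections.}
By Fact~\ref{fact:sos}(b) and \eqref{eq:window},
\[
\phi_i^2\preceq4(M\sigma)^{2i}\,\E[BF^2],\qquad\pi_i^2\preceq2(Mr)^{2i}p_r^2 .
\]
So \eqref{eq:triangular} gives $\|p_ru_i\|\le2s(M\sigma)^i+2\sum_{j<i}(Mr)^{i-j}\|p_ru_j\|$. By induction, $\|p_ru_i\|\le2sM\sigma(3Mr)^{i-1}$. Since $\E B_r^2\preceq2p_r\preceq2p_r^2/p_-$,
\[
\|e_j\|\le\frac{\sigma}{r\sqrt{p_-}}\;s\,(3Mr)^j\le s\,(32\lambda)^{-j/2}.
\]
The last step uses $\sigma^2/(r^2p_-)=O(\ell^6\sqrt\sigma)\le1$.

\emph{Conclusion.}
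Let $\Gamma=\|\omega p\|$. Re-weighting \eqref{eq:five} by $(\omega p)^2$ gives $\cE(F)\le5\Gamma^2$. Lemma~\ref{lem:ladder} then gives $S^2\le5(S+\zeta)\Gamma^2/\lambda$, whence
\[
S\le10\Gamma^2/\lambda+\zeta=\tfrac12c_1\sigma\Gamma^2+\zeta .
\]
On the other hand, Lemma~\ref{lem:slab} gives
\[
S\ge c_1\sigma\Gamma^2-C\sigma^2\,\pE[\omega^2p]\ge c_1\sigma\Gamma^2-C\sigma^2\Gamma .
\]
Therefore $\Gamma=O(\sigma)$, and $\pE p\le\|p\|\le2\Gamma=O(\sigma)$.

\emph{Degree.}
We have $k=\tO(1/\sigma)$, $q=\tO(p_+/r)$ and $m_r=\tO(1/\delta)$. The fields $F$ and $f$ have degree $O(m_\sigma+kqm_r)$. Recursion \eqref{eq:triangular} adds $O(km_r)$, and Lemma~\ref{lem:ladder} adds $O(kJ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $r_1=\Theta(\sqrt\delta/\ell)$ be the coarse scale associated with $11\delta$. First apply Lemma~\ref{lem:twoscale} with $\sigma=r_1$ and the bound $p_+=2$ from Lemma~\ref{lem:slab}. Its coarse scale is $\delta^{1/4}$ up to logarithmic factors. So $p_{r_1}\preceq Cr_1$ at degree $\tO(\delta^{-7/4})$. Now apply the lemma with $\sigma=11\delta$ and $p_+=Cr_1$. This gives $p_{11\delta}\preceq C\delta$ at degree $\tO(\delta^{-2})$.
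\end{proof}

\section{Re-weighting for product and unconditional distributions}\label{sec:product}

\begin{theorem}\label{thm:product}
Suppose that the coordinates of $X$ are independent and centered conditionally on a latent variable $\theta$, and that $\E X_i^4\le K$ for all $i$, where $K\ge1$. Suppose that $\Pr[|\ip{X,u}|\le2\delta]\le\gamma$ for all unit vectors $u$. Then there is $D=(K/\delta)^{O(1)}$ such that, with probability at least $0.999$, $n\ge d^D$ samples have a sample-wise certificate of degree $D$ for $\frac1n\sum_iw_i\le C(\gamma+\delta)$.
\end{theorem}

For a product distribution, take $\theta$ constant. For an unconditional distribution, take $\theta=(|X_i|)_i$.

\begin{proof}
We construct a majorant and apply Lemma~\ref{lem:sampling}. Let $k$ be an integer, chosen at the end. Write $\poly$ for quantities $(K/\delta)^{O(1)}$ that do not depend on $k$.

\emph{The majorant.}
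Let $L=\sqrt K/\delta^2$. Let $X_i'$ be $X_i\mathbf 1\{|X_i|\le L\}$ minus its conditional mean. The coordinates of $X-X'$ are uncorrelated and have variance at most $K/L^2$. So $\E\ip{X-X',v}^2\preceq\delta^4$.

Let $h=\kappa_{\delta^2}*\mathbf 1_{[-1.35\delta,1.35\delta]}$. Then $0\le h\le1$ and $|h^{(j)}|\le\delta^{-3j}$. Also $h(z)\ge1-\delta$ for $|z|\le1.2\delta$, and $h(z)\le\delta$ for $|z|\ge1.5\delta$. Let $g$ be the square of the Taylor polynomial of $h$ of degree $\lceil CkL^2\delta^{-6}\rceil$. On $\R$ we have
\[
1\le10g(z)+(z^2-1.1\delta^2)/(0.3\delta^2).
\]
Together with $(a+b)^2\le1.1a^2+11b^2$, this proves
\[
w\le F:=10\,g(\ip{X',v})+37\delta^{-2}\ip{X-X',v}^2 .
\]

Call $Z$ a \emph{hybrid} if it is a sum of independent centered variables, each either bounded by $2L$ or Gaussian with variance at most $4L^2$, multiplied by affine functions of $v$ whose squares sum to $\preceq Ck$. Symmetrizing by Fact~\ref{fact:sos}(b) and expanding gives $\E Z^{2q}\preceq(CqkL^2)^q$. The Taylor remainder is then negligible, as in Section~\ref{sec:box}, and
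\begin{equation}\label{eq:hybrid}
\E\,g^{(j)}(Z)^2\preceq\poly\qquad(0\le j\le3).
\end{equation}
This and $\E\ip{X-X',v}^4\le CK$ give condition (iii). It remains to show $\pE\,\E g(\ip{X',v})\le\gamma+O(\delta)$.

\emph{Rounding to an actual vector.}
Consider the following experiment on a unit vector $v$. Draw $k^2$ independent indices with probabilities $v_i^2$, and let $\hat p_i$ be their empirical frequencies. Let $H=\{i:\hat p_i\ge1/k\}$, so that $|H|\le k$. For $i\notin H$, put $u_i=\sqrt{\hat p_i}$. For $i\in H$, let $u_i$ be the average of $k^2$ independent signs with mean $v_i$.

The probability of an outcome $o$ is a polynomial $P_o(v)$ of degree $O(k^3)$. It is a sum of squares on the sphere, since $1\pm v_i=\frac12|v\pm e_i|^2$. Write $\mathbf E[\,\cdot\,]=\sum_o\pE[P_o\,\E(\cdot)]$. Under $\mathbf E$, the vector $u$ is an actual random vector, independent of $X$. The usual formulas for the variance of an average are polynomial identities in $v$. For any $s_i\in[0,1]$ they give
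\[
\mathbf E\sum_i(\hat p_i-v_i^2)^2\le\frac1{k^2},\qquad\mathbf E\Bigl(\sum_is_i(\hat p_i-v_i^2)\Bigr)^2\le\frac1{k^2},\qquad\mathbf E\sum_{i\in H}(u_i-v_i)^2\le\frac1k .
\]
By the definition of $H$ and Cauchy--Schwarz, it follows that
\begin{equation}\label{eq:light}
\mathbf E\sum_{i\notin H}v_i^4\le\frac4k,\qquad\mathbf E\Bigl(\sum_{i\notin H}s_i(u_i^2-v_i^2)\Bigr)^2\le\frac4k .
\end{equation}

Condition on $\theta$, and let $\sigma_i^2\le4L^2$ be the variance of $X_i'$. We turn $\ip{X',v}$ into $\ip{X',u}$ in four steps. Each error is bounded by Cauchy--Schwarz and \eqref{eq:hybrid}.
\begin{enumerate}
\item For $i\in H$, interpolate linearly from $v_i$ to $u_i$. The change in $\mathbf Eg$ is at most $\poly\cdot(\mathbf E\sum_{i\in H}(u_i-v_i)^2)^{1/2}$.
\item For $i\notin H$, replace the $X_i'$ one at a time by Gaussians of variance $\sigma_i^2$. Taylor terms of order at most two cancel. The integral remainders total at most
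\[
\poly\cdot\sum_i\bigl(\mathbf E\,\mathbf 1_{i\notin H}v_i^4\bigr)^{1/2}\bigl(\mathbf Ev_i^2\bigr)^{1/2}\le\poly\cdot\Bigl(\mathbf E\sum_{i\notin H}v_i^4\Bigr)^{1/2}.
\]
\item In the Gaussian part, replace $v_i$ by $u_i$. Along the Gaussian interpolation, the derivative is $\frac12\mathbf E[g''(Z)\sum_{i\notin H}\sigma_i^2(u_i^2-v_i^2)]$ for a hybrid $Z$. This is controlled by \eqref{eq:light}.
\item Replace the Gaussians by the $X_i'$ again, using $\sum_{i\notin H}|u_i|^3\le k^{-1/2}$.
\end{enumerate}
Hence $\pE\,\E g(\ip{X',v})\le\mathbf Eg(\ip{X',u})+\poly/\sqrt k$.

Finally, write $|u|^2-1=\sum_{i\in H}(u_i-v_i)(u_i+v_i)+\sum_{i\notin H}(u_i^2-v_i^2)$. The bounds above give $\mathbf E[\mathbf 1_{|u|\le1}(1-|u|^2)^2]\le16/k$. So $|u|\ge0.9$ except with probability $O(1/k)$. For such $u$, the hypothesis and Chebyshev's inequality give $\Pr[|\ip{X',u}|\le1.5\delta]\le\gamma+9\delta^2$. For every outcome, $\E g(\ip{X',u})\le\E h(\ip{X',u})^2+\delta$. Taking $k$ to be a large power of $K/\delta$ completes the proof.
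\end{proof}

\section{List-Decodable Regression}\label{sec:regression}

\begin{theorem}\label{thm:regression}
Let $0<\alpha,\eta<1$ and $|\Theta|\le1$. Among $n$ pairs $(x_i,y_i)$, let a set $\mathcal I$ of $\alpha n$ pairs have $x_i$ drawn independently from an isotropic log-concave distribution and $y_i=\ip{x_i,\Theta}$. The other pairs are arbitrary. There is $D=\tO((\alpha\eta)^{-2})$ such that, if $n\ge d^D$, a semidefinite program of size $n^{O(D)}$ yields a list of $O(1/\alpha)$ vectors. With probability at least $0.99$, the list contains some $\hat\Theta$ with $|\hat\Theta-\Theta|^2\le\eta$.
\end{theorem}

\begin{proof}
The algorithm is that of \cite{KKK}. Consider pseudo-expectations of degree $D$ in variables $(w,z)$, with no sphere constraint, that satisfy
\[
w_i^2=w_i,\qquad\sum_iw_i=\alpha n,\qquad w_i(y_i-\ip{x_i,z})=0,\qquad|z|^2\le1 .
\]
Choose one that minimizes the norm of $\bar w=\pE w$. Comparing it with the true solution gives $\ip{\bar w,\mathbf 1_{\mathcal I}-\bar w}\ge0$. So $\sum_{i\in\mathcal I}\bar w_i\ge|\bar w|^2\ge\alpha^2n$.

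Let $u=z-\Theta$, $W=\frac1{\alpha n}\sum_{i\in\mathcal I}w_i$ and $\gamma=\alpha\eta/8$. Theorem~\ref{thm:main}, applied to the inliers with $\delta=\gamma/C$, gives an SoS identity for $\gamma-W$. Its degree is at most $2q$, for an even $q=\tO(\gamma^{-2})$. Average this identity over $v\mapsto-v$, which splits each square into the squares of its even and odd parts. Substitute $v=u/|u|$ and multiply by $|u|^{2q}$. Each square becomes a sum of squares of polynomials, and the terms $w_i\ip{x_i,u}^2$ vanish under the constraints. So $W|u|^{2q}\preceq\gamma|u|^{2q}$.

Multiplying by powers of $W$ and using $|u|^2\preceq4$ gives $(W|u|^2)^q\preceq(4\gamma)^q$, at degree $O(q)$. Hence $\pE[W|u|^2]\le4\gamma$. Put $\hat\Theta_i=\pE[w_iz]/\bar w_i$ whenever $\bar w_i>0$. By Cauchy--Schwarz,
\[
\sum_{i\in\mathcal I}\bar w_i|\hat\Theta_i-\Theta|^2\le\alpha n\,\pE[W|u|^2]\le\frac\eta2\sum_{i\in\mathcal I}\bar w_i .
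\]
An index drawn with probability $\bar w_i/(\alpha n)$ therefore satisfies $|\hat\Theta_i-\Theta|^2\le\eta$ with probability at least $\alpha/2$. Draw $O(1/\alpha)$ indices and output their $\hat\Theta_i$.
\end{proof}

\appendix

\section{Bounding the tails of the Stein kernel}\label{app:tails}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
We use the notation from the proof of Lemma~\ref{lem:solver}, with $f=Y$. Here $W_0=\int_0^\infty\nabla P_uY\,du=\tau(x)v$, where the matrix $\tau(x)$ has operator norm at most $1/t$.

Pairing $Y=\nabla^*(\tau v)$ with $Y^{2j-1}$ gives $\|Y^j\|^2\le\frac{2j}t\|Y^{j-1}\|^2$. Pairing it with $YG^2$, for a scalar field $G$, gives $\|YG\|^2\le\frac1t\|G\|^2+\frac2t\|YG\|\|\nabla G\|$. Hence
\begin{equation}\label{eq:uncertainty}
\|YG\|\le t^{-1/2}\|G\|+2t^{-1}\|\nabla G\| .
\end{equation}
Let $m=m_\sigma$, $q=5m$ and $Z=Y/R$. Then $R^2=100q/t$ and $\|Z^q\|\le1$. We claim that every vector field $F$ satisfies
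\begin{equation}\label{eq:weighted}
\|Z^q\Pi F\|\le2\|Z^qF\|+\sqrt q\,\|F\| .
\end{equation}

Write $\Pi F=\nabla u$ with $\E u=0$, so that $\|u\|\le\|F\|/\sqrt t$. Put
\[
A_0=\|Z^qF\|,\qquad A_1=\|Z^q\nabla u\|,\qquad a=\|u\|+\|Z^{q+1}u\|.
\]
Both $\|Z^{q-1}u\|$ and $\|Z^qu\|$ are at most $a$. The field $F-\nabla u$ is orthogonal to $\nabla(Z^{2q}u)$, so
\[
A_1^2\le A_0A_1+\frac{2qa}R(A_0+A_1),\qquad\text{and hence}\qquad A_1\le A_0+\frac{4qa}R .
\]
Applying \eqref{eq:uncertainty} to $G=Z^qu$ gives
\[
a\le\|u\|+\frac{a}{R\sqrt t}+\frac2{tR}\Bigl(A_1+\frac{qa}R\Bigr)\le\|u\|+0.12\,a+\frac{2A_1}{tR}.
\]
Therefore $4qa/R\le\frac12\sqrt q\,\|F\|+\frac1{10}A_1$, which proves \eqref{eq:weighted}.

We have $\|Z^qW_0\|\le1/t$ and $\|W_j\|\le1/t$ for all $j$. So \eqref{eq:weighted} gives $\|Z^qW_j\|\le2^{j+1}\sqrt q/t$. Thus both $\|U\|$ and $\|Z^qU\|$ are at most $2^{J+2}\sqrt q/t$. Since $J\le m$,
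\[
\pE\,\E[(1+|U|^2)N_\sigma(Y)]\le2e^{-3m}\bigl(1+4^{m+2}q/t^2\bigr)\le e^{-m}.\qedhere
\]
\end{proof}

\section{A lower bound on the degree of sample-wise certificates}

\begin{proposition}\label{prop:lower}
Let $D\ge1$ and $d\ge D+3$. For any points $x_1,\dots,x_n\in\R^d$, a sample-wise certificate of degree $D$ for $\frac1n\sum_iw_i\le\gamma$ has $\gamma\ge c/\sqrt D$.
\end{proposition}

\begin{proof}
Each $F_i$ is nonnegative on the sphere and is at least $1$ where $\ip{x_i,v}=0$. It suffices to show that its average over the sphere is at least $c/\sqrt D$. This is clear if $x_i=0$. Otherwise, average $F_i$ over the rotations that fix $x_i$. The result is a polynomial $\phi$ of degree at most $D$ in $z=\ip{x_i,v}/|x_i|$, with $\phi\ge0$ on $[-1,1]$ and $\phi(0)\ge1$.

Let $P_j$ be the orthonormal (Gegenbauer) polynomials for the law of $z$, and let $s=\lceil D/4\rceil$. The Gauss quadrature rule with $2s+1$ nodes integrates $\phi$ exactly. It has a node at $0$ of weight $1/\sum_{j\le s}P_{2j}(0)^2$. The recurrence coefficients are $a_j^2=\frac{j(j+d-3)}{(2j+d-2)(2j+d-4)}$, so for $j\le s$,
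\[
P_{2j}(0)^2=\prod_{i\le j}\frac{a_{2i-1}^2}{a_{2i}^2}\le\frac{4j+d-2}{d-2}\prod_{i\le j}\frac{2i-1}{2i}\le\frac5{\sqrt{2j+1}} .
\]
The weight at $0$ is therefore at least $c/\sqrt D$.
\end{proof}

\end{document}
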